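\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eop}{$\blacksquare$\medskip}

\begin{document}

\title{Limiting absorption for junctions of open waveguides in three-dimensional periodic media.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a three-dimensional crystal in which finitely many semi-infinite periodic line defects meet. We prove the limiting absorption principle outside a closed countable set of energies, in the pass bands as well as in the gaps. In particular, there is no singular continuous spectrum. For Schr\"odinger and Helmholtz crystals no smallness, symmetry or genericity is assumed; for general elliptic systems we need one condition on the Fermi surfaces. At energies where the Bloch waves can be labelled analytically, we also prove asymptotic completeness.

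\medskip

Keywords: open waveguide, line defect, limiting absorption principle, singular continuous spectrum, Mourre estimate

\medskip

MSC: 35P25, 47A10, 47A40, 78A50
\end{abstract}

\section{Introduction.}

\subsection{Preamble.}

Circuits in photonic and phononic crystals are made of line defects which meet at bends, splitters and crossings. These waveguides have no walls. In a pass band of the crystal, a wave may leave one arm, travel through the bulk and be scattered by another arm.

The location of the spectrum of such structures is well understood. A line defect can create spectrum in a gap \cite{KO}, and the essential spectrum of a planar junction is the union of the spectra of the crystal and of the straight waveguides \cite{CNT}. Our subject is the nature of this spectrum. Does the solution of the problem with small absorption converge as the absorption vanishes? Can there be singular continuous spectrum? Does every wave that is not trapped end up in the bulk or in the arms?

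We treat these questions in dimension three, for any number of arms. The main result, Theorem \ref{LAP} in Section \ref{s52}, answers the first two: the limit exists outside a closed countable set of energies, and the singular continuous spectrum is empty. Theorem \ref{AC} answers the third under an additional restriction on band crossings. We compare these statements with earlier work in Section \ref{s14}.

\subsection{The crystal.}

By a medium we mean a Hermitian form
\[
\mathfrak a(u,v)=\sum_{p,p'=1}^3(a_{pp'}\partial_{p'}u,\partial_pv)+(qu,v),\qquad u,v\in H^1(\R^3)^n,
\]
with bounded measurable matrix coefficients, together with a density $\varrho>0$ such that $\varrho^{\pm1}\in L^\infty$. We assume the G\aa rding inequality. After a common shift of the spectral parameter, all media below satisfy $\mathfrak a(u,u)\ge c\|u\|_{H^1}^2$. If $\mathcal L$ is the operator of the form, the problem $\mathcal Lu=\mu\varrho u$ corresponds to the self-adjoint operator $\varrho^{-1/2}\mathcal L\varrho^{-1/2}$ in $L^2(\R^3)^n$.

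The crystal is a $\Z^3$-periodic medium, with operator $\cA_0$. Other lattices reduce to this one by a linear change of variables. The Fermi surface at energy $\mu$ is the set of $k\in\T=\R^3/2\pi\Z^3$ for which $\cA_0u=\mu u$ has a Bloch solution with quasimomentum $k$.

\subsection{Crystal with a junction of open waveguides.}

Let $m_1,\dots,m_L\in\Z^3$, $L\ge2$, be pairwise non-parallel, and let $d_\ell(x)$ be the distance from $x$ to the line $\R m_\ell$. Each line has two \emph{arms} $j=(\ell,\pm)$, namely the half-lines $\pm\R_+m_\ell$. To each arm we attach a straight waveguide $\cA_j$. This is an $m_\ell$-periodic medium which coincides with the crystal outside a cylinder $\{d_\ell\le r_0\}$. The choice $\cA_j=\cA_0$ describes a missing arm.

The junction is a medium $\cA$ with the following property. Outside some ball, it coincides with $\cA_j$ in the half-cylinder around each arm $j$, and with $\cA_0$ elsewhere.

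We impose one condition, which does not involve the coefficients of the defects.

\medskip
\noindent(F) \emph{For all but countably many energies, the Fermi surface contains no straight segment parallel to a vector $m_\ell\times m_{\ell'}$, $\ell\ne\ell'$.}
\medskip

In Section \ref{s61} we show that (F) always holds for the crystal $-\Delta u+qu=\mu\varrho u$ with bounded measurable $q$ and $\varrho$.

\subsection{Discussion on the main results}\label{s14}

Write $\la x\ra=(1+|x|^2)^{1/2}$. Theorem \ref{LAP} states that the norm limits
\begin{equation}\label{lim}
\lim_{\varepsilon\downarrow0}\ \la x\ra^{-s}(\cA-\mu\mp i\varepsilon)^{-1}\la x\ra^{-s},\qquad s>1/2,
\end{equation}
exist outside a closed countable set. The Fermi surfaces may have flat or conical points. The waveguides may carry modes embedded in the bulk spectrum or lying on its thresholds.

For decaying perturbations of a crystal, limiting absorption and completeness are due to G\'erard and Nier \cite{GN1,GN2}; see also \cite{NG}. A straight periodic waveguide in a homogeneous medium is treated in \cite{FK,KL}, bound states of a straight waveguide in a planar crystal are excluded in \cite{HR}, and junctions of closed periodic waveguides are studied in \cite{FJL}. For junctions of open waveguides, the closest results are those of Epstein and Mazzeo \cite{EM}, based on Vasy's three-body theory \cite{V}; see also \cite{EMQV}. In \cite{EM} the background is homogeneous and each arm is invariant under all translations along its axis. To our knowledge, neither (\ref{lim}) nor the absence of singular continuous spectrum was known in the pass bands of a crystal containing even one bent waveguide.

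The three-body method uses the generator of dilations, which is not available here. Its periodic substitute \cite{GN1} is a vector field on $\T$ transversal to the Fermi surface. A periodic waveguide tolerates this field only if its flow permutes the planes $k\cdot m_\ell=\mathrm{const}$, and different lines impose different requirements. We therefore give each line its own copy of the crystal, in the manner of Faddeev \cite{F}, and its own vector field. Two facts make this possible. At regular points of the Fermi surface, the radiation of one arm has little effect on a non-parallel arm (Proposition \ref{two}). At the finitely many remaining points we have no such estimate, but there all the vector fields can be chosen equal (Proposition \ref{fields}), and the lines share one copy.

\subsection{Structure of the paper}

In Section \ref{s2} we pass to bounded operators on $\Z^3$ and recall the commutator method. Section \ref{s3} deals with the model problems, the crystal and the straight waveguides, and produces the vector fields. In Section \ref{s4} we introduce a decoupled operator and express the resolvent of the junction through it. The two theorems are proved in Section \ref{s5}. Section \ref{s6} contains concrete problems and the questions left open.

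\section{Reduction to an operator on the lattice}\label{s2}

\subsection{The inverse operator}

We identify $L^2(\R^3)^n$ with $\cH=\ell^2(\Z^3;\mathfrak h)$, where $\mathfrak h=L^2((0,1)^3)^n$. From now on $x,y\in\Z^3$, and $\cH_s$ is the space with norm $\|u\|_s=\|\la x\ra^su\|$. Put
\[
H=\cA^{-1},\qquad H_0=\cA_0^{-1},\qquad H_j=\cA_j^{-1},\qquad W_j=H_j-H_0 .
\]
The resolvents of $H,H_0,H_j$ are denoted by $G,G_0,G_j$. We have
\begin{equation}\label{inv}
G(1/\mu)=(H-1/\mu)^{-1}=-\mu-\mu^2(\cA-\mu)^{-1},
\end{equation}
so it suffices to study $G(z)$ near real points $\lambda\neq0$.

The matrix elements of these operators are compact by Rellich's theorem, and they decay exponentially in $|x-y|$ by the Combes--Thomas estimate \cite{CT}. That estimate also holds for $\mathcal L^{-1}$ as a map into $H^1$. Hence the identity $\mathcal L^{-1}-\mathcal L'^{-1}=\mathcal L^{-1}(\mathcal L'-\mathcal L)\mathcal L'^{-1}$ shows that the matrix elements for two media differ by $O(e^{-\beta(|x-y|+D)})$, where $\beta>0$ and $D$ is the distance from $x$ to the set where the media differ.

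Let $\pi_+$ be the indicator of $\{x\cdot m_\ell\ge0\}$, let $\pi_-=1-\pi_+$, and set $U_\ell=\sum_\pm\pi_\pm W_{(\ell,\pm)}\pi_\pm$. The matrix of $H-H_0-\sum U_\ell$ decays exponentially in $|x|+|y|$, and we add this remainder to $U_1$. After decreasing $\beta$ we obtain, for $j=(\ell,\pm)$,
\begin{equation}\label{hyp}
\begin{gathered}
H=H_0+\sum_{\ell=1}^LU_\ell,\qquad \|U_\ell(x,y)\|+\|W_j(x,y)\|\le Ce^{-\beta(|x-y|+d_\ell(x))},\\
\|U_\ell(x,y)-W_j(x,y)\|\le Ce^{-\beta(|x|+|y|)}\quad\text{if }\pm x\cdot m_\ell\ge0 .
\end{gathered}
\end{equation}
Note that $H:\cH_s\to\cH_{s'}$ is compact for $s'<s$. We call an operator \emph{negligible} if its matrix elements are compact and $O(\la x\ra^{-N}\la y\ra^{-N})$ for all $N$. A \emph{conic cut-off} is a smooth function of $x$ which is homogeneous of degree zero outside a ball.

\subsection{Full and partial Floquet--Bloch transforms}

The transform $\hat u(k)=\sum_xe^{-ik\cdot x}u(x)$ maps $\cH_s$ onto the Sobolev space $H^s(\T;\mathfrak h)$. It turns $x$ into $i\nabla_k$, and $H_0$ into multiplication by an analytic family $h(k)$ of compact self-adjoint operators. We identify smooth functions on $\T$ with the corresponding multipliers. For $\lambda\ne0$ let $P(\lambda,k)$ be the orthogonal projection onto $\ker(h(k)-\lambda)$, and let $F_\lambda=\{k:P(\lambda,k)\ne0\}$. This is the Fermi surface at $\mu=1/\lambda$.

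Fix a line and write $m=m_\ell$, $m^*=m/|m|^2$. The partial transform
\[
u\mapsto\sum_{p\in\Z}e^{-i\kappa(x+pm)\cdot m^*}u(x+pm)
\]
turns $x\cdot m^*$ into $i\partial_\kappa$. An operator $T$ commuting with the shift by $m$ becomes a family $T(\kappa)$ in $\ell^2(\Z^3/\Z m;\mathfrak h)$. The operator $H_0(\kappa)$ is unitarily equivalent to multiplication by $h$ on the \emph{slice}
\[
\T_\kappa=\{k\in\T:k\cdot m=\kappa \bmod 2\pi\},
\]
while $W_j(\kappa)$ is compact and analytic in $\kappa$. Values of $\kappa$ are always compared modulo $2\pi$.

\subsection{Positive commutators}\label{s23}

A smooth real vector field $X$ on $\T$ defines the self-adjoint operator
\[
A_X=iX\cdot\nabla_k+\tfrac i2\operatorname{div}X,\qquad\text{and}\qquad i[H_0,A_X]=X\cdot\nabla h .
\]
For $s\ge0$ the operator $\la A_X\ra^s\la x\ra^{-s}$ is bounded.

Let $T$ and $B$ be bounded and self-adjoint. We say that $B$ is \emph{positive on $T$ at $\lambda$} if
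\begin{equation}\label{pos}
B+C(T-\lambda)^2\ge c\qquad\text{for some }C,c>0 .
\end{equation}
Equivalently, there is $c'>0$ such that $\liminf\la Bu_n,u_n\ra\ge c'$ whenever $\|u_n\|=1$ and $(T-\lambda)u_n\to0$.

We use the following results \cite{M,JMP,J,ABG}. Let $A$ be self-adjoint and $B=i[T,A]$. If $B$ is bounded, then $\la Be,e\ra=0$ for every eigenvector $e$ of $T$ (the virial theorem). Suppose that all iterated commutators of $T$ with $A$ are bounded, and that (\ref{pos}) holds up to a compact operator. Then $T$ has finitely many eigenvalues in an interval around $\lambda$, which depends only on $C$ and $c$. Near every other point of this interval, and for $s>1/2$:

(i) the function $\la A\ra^{-s}(T-z)^{-1}\la A\ra^{-s}$ extends norm-continuously to the real axis from either side;

(ii) the function $\la A\ra^{s-1}1_{\R_\mp}(A)(T-z)^{-1}\la A\ra^{-s}$ is bounded for $\pm\im z>0$.

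\noindent If no compact operator is needed, there are no eigenvalues in the interval.

\begin{lemma}\label{weyl}
Let $T-T_0$ and $B-B_0$ be compact. If $B_0$ is positive on $T_0$ at $\lambda$, and $\la Be,e\ra\ge c\|e\|^2$ on $\ker(T-\lambda)$ with $c>0$, then $B$ is positive on $T$ at $\lambda$.
\end{lemma}

\pf Let $\|u_n\|=1$, $(T-\lambda)u_n\to0$ and $u_n\rightharpoonup e$. Then $Te=\lambda e$, and $r_n=u_n-e$ satisfies $(T_0-\lambda)r_n\to0$. It remains to note that $\la Bu_n,u_n\ra=\la Be,e\ra+\la B_0r_n,r_n\ra+o(1)$ and $\|e\|^2+\|r_n\|^2\to1$. \eop

\section{The model problems}\label{s3}

In this section we build a countable set $\cT$ of exceptional energies. For each line we also build a countable family $\cG_\ell$ of analytic curves $\kappa=g(\lambda)$, each defined on an open interval. Both are enlarged several times. We use repeatedly that a proper analytic subset of a connected real analytic manifold is a countable union of connected analytic submanifolds of smaller dimension \cite{BM}.

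To begin with, $\cT$ consists of $0$ and the values of $\lambda$ excepted in (F). Then
\begin{equation}\label{noeig}
\ker(H_0(\kappa)-\lambda)=\{0\}\qquad\text{for }\lambda\notin\cT\text{ and all }\ell,\kappa .
\end{equation}
Otherwise the analytic set $F_\lambda\cap\T_\kappa$ would have positive area. It would then contain a component of $\T_\kappa$, and hence a segment forbidden by (F).

\subsection{Strata of the Bloch variety}\label{s31}

Let $\mathcal B=\{(\lambda,k):\lambda\ne0,\ k\in F_\lambda\}$. We call $(\lambda_0,k_0)\in\mathcal B$ \emph{regular} if near $k_0$ there are analytic orthonormal eigenvectors of $h(k)$ which span $\ker(h(k_0)-\lambda_0)$ at $k=k_0$. Regular points form a relatively open set. The other points are \emph{singular}, and $S_\lambda$ denotes the compact set of $k$ for which $(\lambda,k)$ is singular.

Near $(\lambda_0,k_0)$ the relevant part of $h(k)$ is unitarily equivalent to an analytic Hermitian matrix $\mathsf M(k)$. Let $\Delta(k)\not\equiv0$ be the discriminant of the square-free part of its characteristic polynomial. By \cite{PR}, the matrix $\mathsf M$ is diagonalized by an analytic unitary matrix near every point where $\Delta$ is a monomial in real analytic coordinates times a non-vanishing function. This applies outside the singular locus of the reduced complex surface $\{\Delta=0\}$, and that locus has dimension at most one. Thus the singular points lie locally in an analytic subset $\mathcal S'$ of $\mathcal B$ of dimension at most one. Countably many such sets cover them all.

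By induction on the dimension, we cover $\mathcal B$, and separately each $\mathcal S'$, by countably many connected analytic submanifolds contained in it, called \emph{strata}. We do this so that the following numbers are constant on each stratum: the rank of $P(\lambda,k)$, the rank of $d\lambda$, and the ranks of the maps $(\lambda,k\cdot m_\ell)$. Differentiating $(h-\lambda)P=0$ along a tangent vector $(\dot\lambda,\xi)$ of a stratum gives
\begin{equation}\label{FH}
P\,(\xi\cdot\nabla h)\,P=\dot\lambda P .
\end{equation}

If $\lambda$ is constant on a stratum, we add its value to $\cT$. For the other $\lambda$ the section of each $\mathcal S'$ is a countable analytic set, hence discrete. Therefore
\begin{equation}\label{fin}
S_\lambda\text{ is finite for }\lambda\notin\cT .
\end{equation}
On the remaining strata $d\lambda\ne0$. If $(\lambda,k\cdot m_\ell)$ has rank one on such a stratum, its image is covered by countably many analytic curves $\kappa=g(\lambda)$, and we put these in $\cG_\ell$. If the rank is two, there are tangent vectors $(1,\xi)$ with any prescribed value of $\xi\cdot m_\ell$.

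\subsection{Guided modes}\label{s32}

Fix an arm $j=(\ell,\pm)$ and put $\varpi=e^{-\beta d_\ell/4}$. The next proof uses the contour deformation of \cite{G}.

\begin{lemma}\label{cont}
Let $\lambda_0\notin\cT$, and let $(\lambda_0,\kappa_0)$ lie on no curve of $\cG_\ell$. Then $\Phi(z,\kappa)=\varpi(H_0(\kappa)-z)^{-1}\varpi$ extends holomorphically from either half-plane $\pm\im z>0$ to a complex neighbourhood of $(\lambda_0,\kappa_0)$.
\end{lemma}

\pf Each $(\lambda_0,k)\in\mathcal B$ with $k\in\T_{\kappa_0}$ lies on a stratum of rank two. By (\ref{FH}) and a partition of unity, there is a smooth field $X\perp m$ on $\T_0$ such that
\[
X(k)\cdot\nabla h+C(h-\lambda)^2\ge c,\qquad h=h(k+\kappa m^*),
\]
for $k\in\T_0$ and real $(\lambda,\kappa)$ near $(\lambda_0,\kappa_0)$.

Let $t,\varepsilon\ge0$ be small, and suppose that $h(k+\kappa m^*-itX)e=(\lambda+i\varepsilon)e$ with $\|e\|=1$. Then $\|(h-\lambda)e\|=O(t+\varepsilon)$. The imaginary part of the scalar product with $e$ gives $0=t\la X\cdot\nabla h\,e,e\ra+\varepsilon+O(t^2)\ge ct/2+\varepsilon$. So $t=\varepsilon=0$.

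The matrix element of $(H_0(\kappa)-z)^{-1}$ is the mean over $\T_0$ of $e^{ik\cdot(x-y)}(h(k+\kappa m^*)-z)^{-1}$. For $\im z>0$, Stokes' theorem allows us to move the surface of integration to $k-itX(k)$ with a small fixed $t>0$. The new integral is holomorphic near $(\lambda_0,\kappa_0)$ and is $O(e^{Ct(d_\ell(x)+d_\ell(y))})$. The weights absorb this growth. For $\im z<0$ take $t<0$. \eop

The operator $\widetilde W(\kappa)=\varpi^{-1}W_j(\kappa)\varpi^{-1}$ is compact and analytic. By self-adjointness, $1+\Phi\widetilde W$ is invertible for real $\kappa$ and $z$ in the original half-plane. So the real points near $(\lambda_0,\kappa_0)$ where it is not invertible form a proper analytic subset of the plane.

Now let $H_j(\kappa)e=\lambda e$ with $\lambda\notin\cT$ and $(\lambda,\kappa)$ near $(\lambda_0,\kappa_0)$. We have
\[
e=-(H_0(\kappa)-\lambda-i\varepsilon)^{-1}(W_j(\kappa)e+i\varepsilon e).
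\]
The contribution of $i\varepsilon e$ tends to zero by (\ref{noeig}), whence $(1+\Phi\widetilde W)\varpi e=0$. Countably many neighbourhoods suffice. We can therefore enlarge $\cT$ and $\cG_\ell$ so that every pair $(\lambda,\kappa)$ with $\lambda\notin\cT$ and $\ker(H_j(\kappa)-\lambda)\ne\{0\}$ lies on a curve of $\cG_\ell$. We do this for all arms.

Some of these curves are thresholds, where no analytic perturbation theory is available. The following argument does not need it. For $g\in\cG_\ell$ consider the separable metric space of pairs $(\lambda,e)$ with $\|e\|=1$ and $H_j(g(\lambda))e=\lambda e$. Fix a countable base of its topology. Whenever $\lambda$ is constant on a non-empty member of the base, add its value to $\cT$. Then each pair with $\lambda\notin\cT$ is a limit of pairs $(\lambda_n,e_n)$ with $\lambda_n\ne\lambda$. Divide the identity
\[
\la(H_j(g(\lambda_n))-H_j(g(\lambda)))e,e_n\ra=(\lambda_n-\lambda)\la e,e_n\ra
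\]
by $\lambda_n-\lambda$ and pass to the limit. This gives
\begin{equation}\label{vel}
g'(\lambda)\la\partial_\kappa H_j(g(\lambda))e,e\ra=1 .
\end{equation}

Finally, we add to $\cT$ all $\lambda$ at which two curves of one family $\cG_\ell$ meet with different derivatives. Such values are isolated for each pair of curves, so $\cT$ remains countable.

\begin{proposition}\label{slow}
Let $\lambda\notin\cT$. There are real numbers $c_\ell(\kappa)$ and real vectors $\xi_\ell(k)$, $k\in F_\lambda$, such that
\begin{gather*}
\xi_\ell(k)\cdot m_\ell=c_\ell(k\cdot m_\ell),\qquad P\,(\xi_\ell(k)\cdot\nabla h(k))\,P=P,\\
c_\ell(\kappa)\la\partial_\kappa H_j(\kappa)e,e\ra=\|e\|^2\quad\text{for }e\in\ker(H_j(\kappa)-\lambda),\ j=(\ell,\pm).
\end{gather*}
For $k\in S_\lambda$ the vector $\xi_\ell(k)$ does not depend on $\ell$.
\end{proposition}

\pf Put $c_\ell(\kappa)=g'(\lambda)$ if $\kappa=g(\lambda)$ for some $g\in\cG_\ell$, and $c_\ell(\kappa)=0$ otherwise. The last identity is (\ref{vel}). Given $k$, choose a stratum through $(\lambda,k)$. It has a tangent vector $(1,\xi)$ with $\xi\cdot m_\ell=c_\ell(k\cdot m_\ell)$: this can be prescribed in rank two and is automatic in rank one. Now use (\ref{FH}). For $k\in S_\lambda$ choose one stratum of dimension one for all $\ell$; its vector $\xi$ is unique. \eop

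\subsection{Vector fields adapted to a line}

No continuity is claimed in Proposition \ref{slow}, and we now pass to smooth objects. A smooth field $X$ is \emph{adapted} to the line $\ell$ if $X(k)\cdot m=c(k\cdot m)$ for a smooth periodic function $c$. Then $X=c\,m^*+X'$ with $X'\perp m$, and
\begin{equation}\label{split}
A_X=c(k\cdot m)\,x\cdot m^*+X'(k)\cdot x'+\tfrac i2\operatorname{div}X,
\end{equation}
where $x'$ is the component of $x$ orthogonal to $m$.

Let $\mathcal C_\ell$ be the class of operators whose matrix elements are compact and $O(\la x-y\ra^{-N}\la d_\ell(x)\ra^{-N})$ for all $N$, and whose commutator with the shift by $m$ is negligible. By (\ref{hyp}) it contains $U_\ell$ and $W_{(\ell,\pm)}$. It is stable under multiplication by smooth multipliers and by $x'$, and under commutation with $x\cdot m^*$. For $T\in\mathcal C_\ell$, the Fourier series of $c$ shows that $[c(k\cdot m),T]$ is negligible. Hence, by (\ref{split}),
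\begin{equation}\label{class}
[A_X,\mathcal C_\ell]\subset\mathcal C_\ell .
\end{equation}
The same operations preserve rapid decay in the distance from one arm.

For $j=(\ell,\pm)$ the operator $B_j=i[H_j,A_X]$ commutes with the shift by $m$. Its fibre is $c(\kappa)\partial_\kappa H_j(\kappa)+i[H_j(\kappa),A_{X'}]$, since $A_{X'}$ acts within each slice. This fibre is norm-continuous in $\kappa$ and is a compact perturbation of the fibre of $X\cdot\nabla h$. The virial theorem for $A_{X'}$ gives
\begin{equation}\label{vir}
\la B_j(\kappa)e,e\ra=c(\kappa)\la\partial_\kappa H_j(\kappa)e,e\ra\qquad\text{for every eigenvector $e$ of }H_j(\kappa).
\end{equation}

\begin{proposition}\label{fields}
Let $\lambda\notin\cT$. There are fields $X_\ell$ adapted to the lines $\ell=1,\dots,L$ such that:

(a) $X_\ell\cdot\nabla h$ is positive on $H_0$ at $\lambda$;

(b) for $j=(\ell,\pm)$ and all $\kappa$, the form of $i[H_j,A_{X_\ell}](\kappa)$ on $\ker(H_j(\kappa)-\lambda)$ has a positive lower bound;

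(c) all $X_\ell$ coincide in a neighbourhood of $S_\lambda$.
\end{proposition}

\pf Fix $\ell$ and $\kappa_0$. For $k_0\in F_\lambda\cap\T_{\kappa_0}$ we have $\xi_\ell(k_0)\cdot\nabla h(k)+C(h(k)-\lambda)^2\ge c$ near $k_0$. We patch these constant vectors by a partition of unity, using $c_\ell(\kappa_0)m^*$ away from $F_\lambda\cap\T_{\kappa_0}$. The resulting field $X^{\kappa_0}$ satisfies $X^{\kappa_0}\cdot m=c_\ell(\kappa_0)$, and it has property (a) on the slices near $\T_{\kappa_0}$. By (\ref{fin}) we can make it equal to $\xi_\ell(k_0)$ near each $k_0\in S_\lambda\cap\T_{\kappa_0}$.

By (\ref{vir}), Proposition \ref{slow} and Lemma \ref{weyl}, the corresponding $B_j(\kappa_0)$ is positive on $H_j(\kappa_0)$ at $\lambda$. Inequality (\ref{pos}) persists for $\kappa$ near $\kappa_0$, so (b) holds for these $\kappa$.

We now patch the fields $X^{\kappa_0}$ by a partition of unity in the variable $k\cdot m$. Near each of the finitely many values $\kappa_0=k_0\cdot m$, $k_0\in S_\lambda$, we use only $X^{\kappa_0}$. This gives (c). Properties (a) and (b) survive convex combinations, the latter by (\ref{vir}). \eop

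\section{The decoupled operator}\label{s4}

\subsection{Definition and resolvent estimates}\label{s41}

Fix $\lambda_0\notin\cT$ and the fields of Proposition \ref{fields}, and put $X_0=X_1$. Choose smooth real functions $\theta,\psi$ on $\T$ with $\theta^2+\psi^2=1$, such that $\psi=0$ near $S_{\lambda_0}$ and all $X_\ell$ coincide near $\operatorname{supp}\theta$. If $S_{\lambda_0}=\varnothing$, take $\theta=0$ and $\psi=1$.

We work in $\cH^{L+1}$, with components numbered $0,\dots,L$. Let $\Psi_\ell u$ have $\theta u$ in place $0$, $\psi u$ in place $\ell$, and zeros elsewhere. Thus $\Psi_\ell$ is an isometry. Put $\mathbf H_0=H_0\oplus\dots\oplus H_0$ and
\[
\mathbf H=\mathbf H_0+\sum_{\ell=1}^L\Psi_\ell U_\ell\Psi_\ell^*,\qquad
\mathbf H_j=\mathbf H_0+\Psi_\ell W_j\Psi_\ell^*,\qquad
\mathbf A=A_{X_0}\oplus\dots\oplus A_{X_L},
\]
where $j=(\ell,\pm)$. Since $X_0=X_\ell$ near $\operatorname{supp}\theta$, the iterated commutators of $\mathbf A$ with the terms containing $\Psi_\ell$ do not change if $\mathbf A$ is replaced by $A_{X_\ell}$ in every place. By (\ref{class}), all iterated commutators of $\mathbf H$ and $\mathbf H_j$ with $\mathbf A$ are bounded. Write $\mathbf B=i[\mathbf H,\mathbf A]$ and $\mathbf B_j=i[\mathbf H_j,\mathbf A]$.

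We first consider one arm. We have $\mathbf H_j\Psi_\ell=\Psi_\ell H_j$, and $\mathbf H_j=\mathbf H_0$ on the orthogonal complement of the range of $\Psi_\ell$. By (\ref{noeig}), $\ker(\mathbf H_j(\kappa)-\lambda_0)=\Psi_\ell\ker(H_j(\kappa)-\lambda_0)$. Moreover $\Psi_\ell^*\mathbf A\Psi_\ell=\theta A_{X_\ell}\theta+\psi A_{X_\ell}\psi=A_{X_\ell}$, so that $\Psi_\ell^*\mathbf B_j\Psi_\ell=i[H_j,A_{X_\ell}]$. Lemma \ref{weyl} and Proposition \ref{fields} now apply in each fibre. By continuity and compactness in $\kappa$,
\begin{equation}\label{arm}
\mathbf B_j+C(\mathbf H_j-\lambda_0)^2\ge c .
\end{equation}

We pass to the junction by localizing along the arms, as is done for the essential spectrum in \cite{CNT} and for commutators in \cite{FH}. Take conic cut-offs $\eta_j$ with $\sum\eta_j^2=1$, each vanishing at infinity in a cone around every other arm. Their commutators with $\mathbf H,\mathbf H_j,\mathbf B,\mathbf B_j$ are compact. The operators $\eta_j(\mathbf H-\mathbf H_j)$ and $\eta_j(\mathbf B-\mathbf B_j)$ are negligible. Hence, up to a compact operator,
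\begin{equation}\label{mourre}
\mathbf B+C(\mathbf H-\lambda_0)^2=\sum_j\eta_j\big(\mathbf B_j+C(\mathbf H_j-\lambda_0)^2\big)\eta_j\ge c .
\end{equation}
Since $[\mathbf H,x]$ is bounded, there is $\omega_0>0$ such that all this remains true, with $c/2$ in place of $c$, when a constant vector $\omega$ with $|\omega|\le\omega_0$ is added to all the fields.

Let $I$ be a small open interval around $\lambda_0$, and let $I'$ be $I$ without the finitely many eigenvalues of $\mathbf H$. The resolvents of $\mathbf H$ and $\mathbf H_0$ are denoted by $\mathbf G$ and $\mathbf G_0$. \emph{Until the end of Section \ref{s5}, $z$ ranges over a small complex neighbourhood of a point of $I'$, and all estimates are uniform in $z$. A real $z$ stands for $\lambda\pm i0$, and then $\bar z$ stands for $\lambda\mp i0$.}

We use pseudodifferential operators on $\T$, with $x$ as the covariable. The open cones
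\[
\Gamma_\ell^\pm=\{(k,x):\ \pm X_\ell(k)\cdot x<\omega_0|x|\},\qquad\ell=0,\dots,L,
\]
satisfy $\Gamma_\ell^+\cup\Gamma_\ell^-=\T\times(\R^3\setminus0)$. A \emph{cut-off in $\Gamma$} is a scalar pseudodifferential operator of order zero with microsupport in $\Gamma$. We call $u$ \emph{$t$-regular in $\Gamma$} if $Qu\in\cH_t$ for all such $Q$.

\begin{proposition}\label{model}
For $s>1/2$, the function $\mathbf G(z):\cH_s^{L+1}\to\cH_{-s}^{L+1}$ is norm-continuous up to $I'$ from either side. If $t>-1/2$ and $Q$ is a cut-off in $\Gamma_\ell^\pm$, then
\begin{equation}\label{micro}
\|Q(\mathbf G(z)\mathbf f)_\ell\|_t\le C\|\mathbf f\|_{t+1},\qquad\pm\im z\ge0 .
\end{equation}
The same holds for $\mathbf G_0$.
\end{proposition}

\pf The first claim follows from (\ref{mourre}) and (i) of Section \ref{s23}. For (\ref{micro}) take the upper sign. After splitting $Q$ into finitely many pieces and choosing $\omega$ for each, we may assume that the principal symbol $a=(X_\ell+\omega)\cdot x$ of $A=A_{X_\ell+\omega}$ is negative on the microsupport of $Q$.

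By ellipticity and interpolation, $Q\la A\ra^{-t}$ maps $\cH$ into $\cH_t$. Together with (ii), this controls the part $1_{\R_-}(A)(\mathbf G\mathbf f)_\ell$.

For the other part, the parabolic parametrix construction gives operators $Q(\tau)$, $0\le\tau\le1$, whose leading symbol is $e^{\tau a}$ times that of $Q$. They satisfy $Q(0)=Q$, while $Q(1)$ and $Q'(\tau)-Q(\tau)A$ are smoothing. Integrating the derivative of $Q(\tau)e^{-\tau A}1_{[0,\infty)}(A)$, we see that $Q1_{[0,\infty)}(A)\la A\ra^N$ maps $\cH$ into $\cH_N$ for all $N$. So (i) controls this part. \eop

We also need a uniqueness statement of the type proved by Isozaki \cite{I}.

\begin{lemma}\label{uniq}
Let $s>1/2$ and $t>s-1$. If $y\in\cH_{-s}$ is $t$-regular in $\Gamma_\ell^\pm$ and $g=(H_0-\lambda)y\in\cH_{t+1}$, then $y=G_0(\lambda\pm i0)g$.
\end{lemma}

\pf Let $f$ have finite support. By Proposition \ref{model}, $\phi=G_0(\lambda\mp i0)f$ belongs to $\cH_{-s}$ and is $t$-regular in $\Gamma_\ell^\mp$. Take $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $0$. The commutators $C_R=[H_0,\chi(x/R)]$ tend to zero, as $R\to\infty$, in the class of pseudodifferential operators of any order greater than $-1$. Write $1=Q^++Q^-$ with cut-offs in $\Gamma_\ell^+$ and $\Gamma_\ell^-$. On the microsupport of each term, one of $y,\phi$ is $t$-regular and the other lies in $\cH_{-s}$. Since $t-s>-1$, we get $\la C_Ry,\phi\ra\to0$. Hence $\la y,f\ra=\la g,\phi\ra$. \eop

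\subsection{Interaction of two non-parallel arms}

Let $R$ run over $1,2,4,\dots$, and let $1=\sum_R\chi_R(x)$ be a dyadic partition of unity, with $\chi_R$ supported in the shell $\{R/2\le\la x\ra\le2R\}$. A large integer $M$ is fixed in the next proposition.

We call $\alpha$ a \emph{source of type $(\ell,R,z)$ and size $\sigma$} if $\alpha=(H_0-z)a+b$, where $\alpha$ and $a$ are supported in the shell and
\begin{equation}\label{src}
\|\la d_\ell\ra^M\alpha\|+\|a\|+R\|b\|+\|b\|_1\le\sigma R^{1/2}.
\end{equation}
Such a source is concentrated near the line. Its norm may be as large as that of a guided wave, but it radiates only a bounded amount. Commuting $H_0$ with $\chi_R$ shows that, for any real $r$ and any $\alpha=(H_0-z)a+b$,
\begin{equation}\label{cutsrc}
\chi_R\alpha\ \text{ is a source of size }\ CR^{-r-1/2}\big(\|\la d_\ell\ra^M\alpha\|_r+\|a\|_r+\|b\|_{r+1}\big).
\end{equation}

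Fix a real $\rho\in C^\infty(\T)$ which vanishes near $S_{\lambda_0}$ and equals $1$ on $\operatorname{supp}\psi$.

\begin{proposition}\label{two}
There are $M$ and $\gamma\in(0,1)$ such that the following holds for $z$ near $\lambda_0$. If $\alpha,\alpha'$ are sources of size $1$ and of types $(\ell,R,z)$ and $(\ell',R',\bar z)$, with $\ell\ne\ell'$, then
\[
|\la G_0(z)\rho\alpha,\alpha'\ra|\le C\max(R,R')^{-\gamma}.
\]
\end{proposition}

\pf Put $\Lambda=\max(R,R')$ and $\nu=m_\ell\times m_{\ell'}$. By a partition of unity we may assume that $\rho$ is supported near a point $k_0\notin S_{\lambda_0}$. There $(h(k)-z)^{-1}$ is the sum of a uniformly smooth term and finitely many terms $(E(k)-z)^{-1}\la\cdot,e(k)\ra e(k)$, with $E$ and $e$ analytic and $E(k_0)=\lambda_0$. Proposition \ref{slow} gives $\nabla E(k_0)\ne0$. With $\tilde\alpha(k)=\la\hat\alpha(k),e(k)\ra$, each of the latter terms contributes a constant multiple of
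\begin{equation}\label{int}
\int\frac{\rho\,\tilde\alpha\,\overline{\tilde\alpha'}}{E-z}\,dk .
\end{equation}
We have $|\int(E-z)^{-1}\varphi\,dk|\le C\|\varphi\|_{C^1}$ for $\varphi$ supported near $k_0$, so we may assume that $\Lambda$ is large.

Let $J=\nu\cdot\nabla E$. This function vanishes where the group velocity lies in the plane of the two lines. Take $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$ and a small $\epsilon>0$, and put
\[
\zeta_1=\zeta(\Lambda^{1-\epsilon}|E-z|),\qquad\zeta_2=\zeta(\Lambda^{1/4}J).
\]
We split (\ref{int}) according to $1=(1-\zeta_1)+\zeta_1(1-\zeta_2)+\zeta_1\zeta_2$.

\emph{The smooth term and the first two parts.} Expand $\hat\alpha$ and $\hat\alpha'$ as sums over $x$ and $y$. This produces integrals with the factor $e^{ik\cdot w}$, where $w=y-x$, and each of them is $O(\Lambda^2)$. By (\ref{src}),
\begin{equation}\label{l1}
\sum_x\la d_\ell(x)\ra^M\|\alpha(x)\|\le C\Lambda^2,
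\end{equation}
and similarly for $\alpha'$. So the pairs with $d_\ell(x)+d_{\ell'}(y)\ge\Lambda^{1/2}$ contribute $O(\Lambda^{6-M/2})$. For the other pairs, $|w|\ge c\Lambda$ and $|\nu\cdot w|\le C\Lambda^{1/2}$.

In the smooth term and the first part we integrate by parts in the direction $w_0=w/|w|$. Each step gains at least $\Lambda^{-\epsilon}$. In the second part we use the field
\[
Y=w_0-J^{-1}(w_0\cdot\nabla E)\,\nu .
\]
Since $Y\cdot\nabla E=0$, the factor $\zeta_1/(E-z)$ is never differentiated. Since $|J|\ge\Lambda^{-1/4}$, we have $Y\cdot w\ge|w|/2$ and $|Y|\le C\Lambda^{1/4}$, and each derivative costs at most $\Lambda^{1/4}$. So each step gains $\Lambda^{-1/2}$, and we finish with the $C^1$ bound above. These pairs contribute $O(\Lambda^{-N})$ for all $N$.

\emph{The third part.} Let $|t-z|\le2\Lambda^{\epsilon-1}$ with $t$ real. We apply the trace inequality $\|\varphi\|^2_{L^2(E=t)}\le C\|\varphi\|_{L^2}\|\varphi\|_{H^1}$ to $\tilde a$ and $\tilde b$. Since $\tilde\alpha=(E-z)\tilde a+\tilde b$, the bound (\ref{src}) gives
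\begin{equation}\label{trace}
\|\tilde\alpha\|_{L^2(E=t)}\le C(1+R|t-z|)\le C\Lambda^\epsilon,
\end{equation}
and similarly for $\alpha'$.

The vector $\nabla E(k_0)$ is not parallel to both lines. By symmetry assume that it is not parallel to $m_\ell$. Then we may use analytic coordinates $(t,\kappa,\tau)$ on a cube around $k_0$, with $t=E$ and $\kappa=k\cdot m_\ell$. All derivatives of $k\cdot x$ in $\tau$ are $O(d_\ell(x))$. So (\ref{l1}) bounds the first $M$ derivatives of $\tilde\alpha$ in $\tau$ by $C\Lambda^2$. Interpolation with (\ref{trace}) and the Sobolev embedding in $\tau$ yield
\begin{equation}\label{spread}
\Big(\int\sup_\tau|\tilde\alpha(t,\kappa,\tau)|^2\,d\kappa\Big)^{1/2}\le C\Lambda^{\epsilon+2/M}.
\end{equation}

The $\tau$-curve through $k_0$ has tangent $\nabla E\times m_\ell$, and $J=(\nabla E\times m_\ell)\cdot m_{\ell'}$. If $J$ vanished identically on this curve, the curve would be a segment of $F_{\lambda_0}$ parallel to $\nu$, contrary to (F). If $J(k_0)\ne0$, the third part is absent for a small cube and large $\Lambda$. Otherwise, by analyticity, $|\partial_\tau^pJ|\ge c$ on a small cube for some $p\ge1$. The set of $\tau$ with $|J|\le2\Lambda^{-1/4}$ then has length $O(\Lambda^{-1/(4p)})$, uniformly in $t$ and $\kappa$.

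Write the third part as $\int(t-z)^{-1}\Theta(t)\,dt$, where $\Theta(t)$ is the integral over $\{E=t\}$. By (\ref{trace}), (\ref{spread}) and the Cauchy--Schwarz inequality,
\[
|\Theta|\le C\Lambda^{2\epsilon+2/M-1/(8p)}.
\]
Also $|\Theta'|\le C\Lambda^5$ by (\ref{l1}). Splitting the integral at $|t-\operatorname{Re}z|=\Lambda^{-6}$, we bound it by $C(\sup|\Theta|\log\Lambda+\Lambda^{-1})$. Only finitely many values of $p$ occur, and they do not depend on $\epsilon$ or $M$. It remains to take $\epsilon$ small and $M$ large. \eop

We shrink $I$ so that Proposition \ref{two} applies near all its points.

\subsection{Representation of the resolvent}

From now on
\[
0<\delta\le\gamma/20,\qquad s=\tfrac12+\delta,\qquad s_1=\tfrac12+2\delta,\qquad\mathbf D(z)=\mathbf G_0(z)-\mathbf G(z).
\]
Let $\mathbf N_\ell\alpha$ have zeros in places $0$ and $\ell$, and $\rho\alpha$ in all other places.

\begin{lemma}\label{key}
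If $\alpha$ is a source of type $(\ell,R,z)$ and size $1$, then
\begin{equation}\label{K}
|\la\mathbf D(z)\mathbf N_\ell\alpha,\mathbf g\ra|\le CR^{-\gamma/2}\big(\|\mathbf G(\bar z)\mathbf g\|_{-s}+\|\mathbf G_0(\bar z)\mathbf g\|_{-s}\big).
\end{equation}
In particular, $\|\mathbf D(z)\mathbf N_\ell\alpha\|_{-s}\le CR^{-\gamma/2}$.
\end{lemma}

\pf Let $z$ be non-real. By the resolvent identity, the component $\ell'\ge1$ of $\mathbf D(\bar z)\mathbf g$ equals $G_0(\bar z)\alpha'$, where $\alpha'=\psi U_{\ell'}\Psi_{\ell'}^*\mathbf G(\bar z)\mathbf g$. Apply (\ref{cutsrc}) with this component as $a$, with $b=0$ and $r=-s$. It shows that $\chi_{R'}\alpha'$ is a source of type $(\ell',R',\bar z)$, of size $CR'^\delta$ times the bracket in (\ref{K}). Now use Proposition \ref{two} and $\sum_{R'}\max(R,R')^{-\gamma}R'^\delta\le CR^{-\gamma/2}$.

For real $z$ we pass to the limit. This is allowed because changing $z$ by $\varepsilon$ changes the size of $\alpha$ by $O(R\varepsilon)$. \eop

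Let $z$ be non-real, $u\in\cH$ and $f=(H-z)u$. Define
\[
\mathbf Ju=(\theta u,\psi u,\dots,\psi u),\qquad\alpha_\ell=\psi U_\ell u,\qquad\mathbf n_R=\sum_\ell\mathbf N_\ell\chi_R\alpha_\ell .
\]
Since $\Psi_\ell^*\mathbf Ju=u$, we have $(\mathbf H-z)\mathbf Ju=\mathbf Jf-\sum_R\mathbf n_R$. The vector $\mathbf u=\mathbf Ju+\mathbf G_0(z)\sum_R\mathbf n_R$ therefore satisfies
\begin{equation}\label{rep}
\mathbf u=\mathbf G(z)\mathbf Jf+\sum_R\mathbf D(z)\mathbf n_R .
\end{equation}
Its components are
\begin{equation}\label{comp}
u_0=\theta u,\qquad u_\ell=G_0(z)(\psi f-\alpha_\ell),\qquad\text{so that}\qquad\sum_{\ell\ge1}u_\ell=\psi u+(L-1)\psi G_0(z)f .
\end{equation}
Consequently
\begin{equation}\label{back}
u=\mathbf J^*\mathbf u-(L-1)\psi^2G_0(z)f .
\end{equation}

Let $\eta$ be a conic cut-off which at infinity equals $1$ near the line $\ell$ and $0$ near the other lines. Then
\[
U_\ell u=-(H_0-z)\eta u+\eta f+[H_0,\eta]u+\Big(U_\ell-\eta\sum_{\ell'}U_{\ell'}\Big)u .
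\]
The last operator is negligible, and $[H_0,\eta]$ maps $\cH_r$ into $\cH_{r+1}$. By (\ref{cutsrc}),
\begin{equation}\label{size}
\chi_R\alpha_\ell\ \text{ is a source of type $(\ell,R,z)$ and size }\ CR^{-r-1/2}(\|u\|_r+\|f\|_{r+1}).
\end{equation}
This statement is also valid for real $z$ and $u\in\cH_r$. Taking $r=-s_1$ and applying Lemma \ref{key}, we find that the terms of the series (\ref{rep}) are $O(R^{2\delta-\gamma/2})$ in $\cH_{-s}^{L+1}$. We arrive at the a priori estimate
\begin{equation}\label{apriori}
\|u\|_{-s}\le C\big(\|(H-z)u\|_s+\|u\|_{-s_1}\big).
\end{equation}

\section{Spectrum of the junction}\label{s5}

\subsection{Solutions which carry no energy}

We remove the last term of (\ref{apriori}) by a bootstrap in the spirit of Agmon \cite{A}.

\begin{proposition}\label{bound}
If $\lambda\in I'$ is not an eigenvalue of $H$, then $G(z):\cH_s\to\cH_{-s}$ is uniformly bounded for non-real $z$ near $\lambda$.
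\end{proposition}

\pf Suppose not. Taking adjoints if necessary, we find $z_n=\lambda_n+i\varepsilon_n\to\lambda$ with $\varepsilon_n>0$, and $u_n\in\cH$, such that $\|u_n\|_{-s}=1$ and $f_n=(H-z_n)u_n\to0$ in $\cH_s$. Since $u_n=z_n^{-1}(Hu_n-f_n)$, a subsequence converges in $\cH_{-s_1}$ to a solution $u$ of $Hu=\lambda u$. By (\ref{apriori}), $u\ne0$. We shall prove that $u\in\cH$, which is a contradiction.

\emph{Step 1: $u$ has both an outgoing and an incoming representation.} We have $\varepsilon_n\|u_n\|^2=|\im\la f_n,u_n\ra|\to0$. Put $u_n'=\chi(\varepsilon_nx)u_n$, with $\chi$ as in Lemma \ref{uniq}. Then $u_n'\to u$ in $\cH_{-s_1}$, and for either sign
\[
(H-\lambda_n\mp i\varepsilon_n)u_n'=\chi(\varepsilon_nx)f_n+f_n^\pm,\qquad
\|f_n^\pm\|_p\le C\varepsilon_n^{1-p}\|u_n\|=o(\varepsilon_n^{1/2-p}),\quad0\le p\le1 .
\]
Thus the right-hand sides tend to zero in $\cH_{1-s_1}$. By Proposition \ref{model} and the first resolvent identity, $\mathbf G$ and $\mathbf G_0$ at $\lambda_n\pm i\varepsilon_n$ have norms $O(\varepsilon_n^{-1/2})$ from $\cH^{L+1}$ to $\cH_{-s}^{L+1}$. So the terms containing the right-hand side in (\ref{rep}) and (\ref{comp}) tend to zero in $\cH_{-s}$. By (\ref{size}) and Lemma \ref{key}, dominated convergence applies to the series.

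Define $\alpha_\ell$ and $\mathbf n_R$ from the limit $u$. We conclude that $\mathbf u^\pm=\sum_R\mathbf D(\lambda\pm i0)\mathbf n_R\in\cH_{-s}^{L+1}$ satisfies
\begin{equation}\label{both}
u_0^\pm=\theta u,\qquad(H_0-\lambda)u_\ell^\pm=-\alpha_\ell\quad(\ell\ge1),\qquad\sum_{\ell\ge1}u_\ell^\pm=\psi u .
\end{equation}

\emph{Step 2: microlocal gain.} Suppose that $u\in\cH_r$ with $-s_1\le r<0$, and put $t=\min(r+\gamma/4,0)$. Note that $t>s-1$. Let $Q$ be a cut-off in $\Gamma_\ell^\pm$, and let $v_R=Q(\mathbf D(\lambda\pm i0)\mathbf n_R)_\ell$. From (\ref{size}), Lemma \ref{key} and (\ref{micro}) we get, for all $N>0$,
\[
\|v_R\|_{-s}\le CR^{-r-1/2-\gamma/2},\qquad\|v_R\|_N\le C\|\mathbf n_R\|_{N+1}\le CR^{N+1-r}.
\]
Write $t=-(1-\vartheta)s+\vartheta N$. Interpolation gives
\[
\|v_R\|_t\le CR^{\,t-r+(1-\vartheta)(\delta-\gamma/2)+\vartheta}.
\]
For large $N$ the number $\vartheta$ is small and the exponent is negative. Hence $u_\ell^\pm$ is $t$-regular in $\Gamma_\ell^\pm$ for $\ell=0,\dots,L$.

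\emph{Step 3: global gain.} The two cones cover the phase space, so $\theta u\in\cH_t$ by (\ref{both}). For $\ell\ge1$ write $1=Q^++Q^-$ with cut-offs in $\Gamma_\ell^+$ and $\Gamma_\ell^-$, and put
\[
w_\ell=\sum_\pm Q^\pm u_\ell^\pm\in\cH_t,\qquad g_\ell=\sum_\pm[H_0,Q^\pm]u_\ell^\pm\in\cH_{t+1}.
\]
By (\ref{both}), $(H_0-\lambda)(w_\ell-u_\ell^\pm)=g_\ell$. Lemma \ref{uniq} gives $w_\ell-u_\ell^\pm=G_0(\lambda\pm i0)g_\ell$. Summing over $\ell$, we obtain
\[
\sum_\ell w_\ell-\psi u=G_0(\lambda+i0)\sum_\ell g_\ell=G_0(\lambda-i0)\sum_\ell g_\ell .
\]
By (\ref{micro}) this function is $t$-regular in both $\Gamma_1^+$ and $\Gamma_1^-$, so it lies in $\cH_t$. Therefore $u=\theta^2u+\psi^2u\in\cH_t$. Finitely many repetitions of Steps 2 and 3 give $u\in\cH$. \eop

\subsection{The limiting absorption principle}\label{s52}

We can now state and prove the main result.

\begin{theorem}\label{LAP}
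Assume (F). There is a closed countable set $\mathcal E\subset\R$ such that, for every $s>1/2$, the function $\la x\ra^{-s}(\cA-\mu)^{-1}\la x\ra^{-s}$ extends norm-continuously from each half-plane $\pm\im\mu>0$ to $\R\setminus\mathcal E$. The eigenvalues of $\cA$ lie in $\mathcal E$, and $\cA$ has no singular continuous spectrum.
\end{theorem}

\pf Let $\lambda$ be as in Proposition \ref{bound}, and let $f,g\in\cH_s$. Let $u$ and $u'$ be weak limits in $\cH_{-s}$ of $G(z_n)f$ and $G(\bar z_n')g$, where $z_n$ and $z_n'$ tend to $\lambda$ in the upper half-plane. As above, the convergence is strong in $\cH_{-s_1}$. We claim that
\begin{equation}\label{dual}
\la u,g\ra=\la f,u'\ra .
\end{equation}

Define $\alpha_\ell,\mathbf n_R$ from $u$ and $\alpha_\ell',\mathbf n_R'$ from $u'$. The corresponding sources have size $CR^{2\delta}$. Write $\mathbf D=\mathbf D(\lambda+i0)$. Formulas (\ref{rep}) and (\ref{back}) pass to the limit, and they reduce (\ref{dual}) to
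\begin{equation}\label{dual2}
\sum_R\la\mathbf D\mathbf n_R,\mathbf Jg\ra=\sum_{R'}\la\mathbf D\mathbf Jf,\mathbf n'_{R'}\ra .
\end{equation}
By (\ref{rep}) and (\ref{comp}), for non-real $z$ the component $\ell\ge1$ of $\mathbf D(z)\mathbf Jf-\sum_R\mathbf D(z)\mathbf n_R$ equals $G_0(z)\alpha_\ell$. We pair this identity with $\mathbf n'_{R'}$ and pass to the limit along $z_n$, using Proposition \ref{two} and Lemma \ref{key} for domination. This gives $\la\mathbf D\mathbf Jf,\mathbf n'_{R'}\ra=\sum_R\Xi_{RR'}$, where
\[
\Xi_{RR'}=\la\mathbf D\mathbf n_R,\mathbf n'_{R'}\ra+\sum_{\ell\ne\ell'}\la G_0(\lambda+i0)\rho\chi_R\alpha_\ell,\chi_{R'}\alpha'_{\ell'}\ra .
\]
In the same way, $\la\mathbf D\mathbf n_R,\mathbf Jg\ra=\sum_{R'}\Xi_{RR'}$. So (\ref{dual2}) follows once the double series converges absolutely.

By symmetry let $R\ge R'$. The second part of $\Xi_{RR'}$ is $O(R^{4\delta-\gamma})$ by Proposition \ref{two}. A source $\alpha'$ of size $1$ at scale $R'$ satisfies $\|G_0\alpha'\|_{-s}\le\|a\|_{-s}+C\|b\|_s\le CR'^\delta$. Hence $\|\mathbf G_0(\lambda-i0)\mathbf n'_{R'}\|_{-s}\le CR'^{3\delta}$, and by Lemma \ref{key} the same bound holds for $\mathbf G$. Now (\ref{K}) shows that the first part is $O(R^{5\delta-\gamma/2})$. This proves (\ref{dual}).

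By (\ref{dual}), the limits $u$ and $u'$ do not depend on the sequences. So $G(z):\cH_s\to\cH_{-s}$ has a weak limit as $z\to\lambda$ in either half-plane. Since $\delta$ is arbitrarily small, the identity $G(z)=z^{-2}(HG(z)H-H-z)$ and the compactness of $H$ between weighted spaces give a norm limit for every $s>1/2$.

By Proposition \ref{bound}, a neighbourhood of $\lambda$ is free of eigenvalues of $H$. The limit thus exists at all its points, and the extension is continuous. Let $\mathcal O$ be the open set of points near which $G$ has such extensions for all $s>1/2$. We have shown that every $\lambda_0\notin\cT$ has a neighbourhood $I$ with $I\setminus\mathcal O$ countable. Countably many of these intervals cover $\R\setminus\cT$, so $\R\setminus\mathcal O$ is countable.

Formula (\ref{inv}) transfers the result to $\cA$. By Stone's formula the spectrum is purely absolutely continuous outside $\mathcal E$, and a countable set carries no continuous measure. \eop

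\subsection{Asymptotic completeness}

Let $\mathcal U$ be the open set of $\mu>0$ with $S_{1/\mu}=\varnothing$. We take $\lambda_0\notin\cT$ with $1/\lambda_0\in\mathcal U$. Then $\theta=0$, and $\mathbf H$ is the direct sum of $H_0$ and the operators $H_0+U_\ell$. Let $K\subset I'\cap\mathcal O$ be a compact interval. By (\ref{arm}), the resolvents $G_j$ also have boundary values on $K$.

We first show that for $f\in\cH_s$ and $\lambda\in K$
\begin{equation}\label{rad}
G(\lambda\pm i0)f=G_0(\lambda\pm i0)b_0(\lambda)+\sum_jG_j(\lambda\pm i0)b_j(\lambda).
\end{equation}
Here $b_0$ and $b_j$ are bounded measurable functions with values in $\cH_s$, and the term with index $j$ vanishes far out in a cone around the arm opposite to $j$. We treat the upper sign; the other is analogous.

By (\ref{rep}), (\ref{back}) and (\ref{K}),
\[
|\la G(\lambda+i0)f,g\ra|\le C\sum_{\ell=0}^L\|(H_0+U_\ell-\lambda+i0)^{-1}g\|_{-s},\qquad U_0=0 .
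\]
The Hahn--Banach theorem gives $G(\lambda+i0)f=\sum_\ell y_\ell$, where $y_\ell=(H_0+U_\ell-\lambda-i0)^{-1}b^\ell$ and $\|b^\ell\|_s\le C$. The solution $(b^\ell)$ of least norm is measurable in $\lambda$.

Fix $\ell\ge1$, and write $X_\ell\cdot m=c(k\cdot m)$. Choose smooth functions $\vartheta_\pm(k\cdot m)$ with sum $1$, such that $\pm c>-\omega_0|m|/2$ on $\operatorname{supp}\vartheta_\pm$. Let $\eta_\pm$ be conic cut-offs supported in narrow cones around $\pm m$ and equal to $1$ far out in narrower ones. Put
\[
Q_\pm=\eta_\pm+(1-\eta_+-\eta_-)\vartheta_\pm .
\]
Then $Q_++Q_-=1$, and $W_{(\ell,\pm)}Q_\pm-Q_\pm U_\ell$ is negligible. The commutators $[H_0,Q_\pm]$ have order $-1$. Their microsupport lies where $x$ is near $+m$ in direction and $k\in\operatorname{supp}\vartheta_-$, or near $-m$ and $k\in\operatorname{supp}\vartheta_+$. Both sets are contained in $\Gamma_\ell^+$. By (\ref{micro}) with $t=s-1$, the functions $b_j=(H_j-\lambda)Q_\pm y_\ell$, $j=(\ell,\pm)$, are bounded in $\cH_s$. The same bound holds for non-real $z$, and in the limit we get $Q_\pm y_\ell=G_j(\lambda+i0)b_j$. This proves (\ref{rad}).

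The passage to the time variable uses Kato's theory of smooth operators \cite{K}.

\begin{lemma}\label{time}
Let $T$ be self-adjoint, and let $\varpi$ be bounded, self-adjoint and injective. Suppose that $\varpi(T-\mu-i\varepsilon)^{-1}\varpi$ extends continuously to $\varepsilon=0$ on a compact interval $K'$. Let $\varpi^{-1}b(\mu)$ be bounded, measurable and supported in the interior of $K'$. Then there is $f$ in the range of $1_{K'}(T)$ such that
\[
\frac1{2\pi i}\int e^{-it\mu}(T-\mu-i0)^{-1}b(\mu)\,d\mu-e^{-itT}f\to0\qquad\text{in norm as }t\to+\infty .
\]
If $b(\mu)=\varphi(\mu)f'$ with $\varphi$ smooth, then $f=\varphi(T)f'$.
\end{lemma}

\pf The contribution of $(1-1_{K'}(T))b$ tends to zero by the Riemann--Lebesgue lemma. With $\check b(t)=(2\pi)^{-1}\int e^{-it\mu}b(\mu)\,d\mu$, the rest equals
\[
e^{-itT}\int_{-\infty}^te^{it'T}1_{K'}(T)\check b(t')\,dt' .
\]
By \cite{K}, $\int\|\varpi e^{-itT}1_{K'}(T)v\|^2dt\le C\|v\|^2$ for all $v$. Since $\varpi^{-1}\check b$ is square integrable, duality shows that the integral converges in norm as $t\to+\infty$. Its limit is $f$. \eop

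We now define the channels. The space $\mathcal K_0$ consists of the vectors $f$ for which $e^{-it\cA_0}f\to0$ on every cylinder $\{d_\ell\le r\}$ as $t\to+\infty$. For $j=(\ell,\pm)$, we call $f$ \emph{guided} if almost every fibre of $f$ lies in the closed span of the eigenvectors of $\cA_j(\kappa)$. The evolution of such a vector is small outside a wide cylinder, uniformly in time. The space $\mathcal K_j$ consists of the guided vectors for which $e^{-it\cA_j}f\to0$ on every half-space $\{\pm x\cdot m_\ell\le r\}$. All these spaces are closed.

\begin{theorem}\label{AC}
Assume (F), and let $f$ in the range of $1_{\mathcal U}(\cA)$ be orthogonal to the eigenvectors of $\cA$. Then there are unique $f_0\in\mathcal K_0$ and $f_j\in\mathcal K_j$ such that
\begin{equation}\label{ac}
\Big\|e^{-it\cA}f-e^{-it\cA_0}f_0-\sum_je^{-it\cA_j}f_j\Big\|\to0\qquad\text{as }t\to+\infty .
\end{equation}
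Moreover, $\|f\|^2=\|f_0\|^2+\sum_j\|f_j\|^2$.
\end{theorem}

\pf By their definition, different channels occupy asymptotically disjoint regions. Hence (\ref{ac}) implies the identity for the norms. It follows that the decomposition is unique and that the vectors which admit it form a closed subspace. The interiors of the intervals $K'=\{1/\lambda:\lambda\in K\}$ cover $\mathcal U$ up to a countable set. So it suffices to treat $f=\varphi(\cA)f'$, with $f'\in\cH_s$ and $\varphi$ smooth and supported inside one $K'$.

Combine (\ref{rad}) for the lower sign with (\ref{inv}), multiply by $\varphi(\mu)$, and apply Lemma \ref{time} to each resolvent. The terms without a resolvent disappear by the Riemann--Lebesgue lemma. We obtain (\ref{ac}) with $f_0$ and $f_j$ in the spectral subspaces of $\cA_0$ and $\cA_j$ for $K'$. Furthermore, $e^{-it\cA_j}f_j\to0$ far out in a cone around the arm opposite to $j$.

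It remains to sort these vectors into channels. For all but countably many $\kappa$, Lemma \ref{cont} applies at all but countably many $\lambda$. Outside a further countable set of $\lambda$, the operator $1+\Phi\widetilde W$ is invertible. Near the remaining points, the resolvent identity writes $(H_j(\kappa)-\lambda+i0)^{-1}\varpi v$ as $(H_0(\kappa)-\lambda+i0)^{-1}\varpi v'(\lambda)$ with $v'$ continuous. Lemma \ref{time} and (\ref{inv}) then show that $e^{it\cA_0(\kappa)}e^{-it\cA_j(\kappa)}$ converges strongly on the continuous subspace of $\cA_j(\kappa)$. By dominated convergence, the part of $f_j$ orthogonal to the guided vectors evolves asymptotically under $\cA_0$, and we move it into $f_0$.

The operator $H_0$ has no eigenvalues in $K$. By (\ref{noeig}) and Lemma \ref{cont}, almost every $H_0(\kappa)$ is therefore absolutely continuous on $K$. Local compactness in the fibres and dominated convergence give $f_0\in\mathcal K_0$.

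Each $f_j$ is now guided. Its evolution tends to zero on bounded sets, because $\cA_j$ is absolutely continuous on $K'$. It also tends to zero in every half-cylinder around the opposite arm, because the part we removed leaves all cylinders. Hence $f_j\in\mathcal K_j$. \eop

\section{Concrete problems and possible generalizations}\label{s6}

\subsection{Verification of condition (F)}\label{s61}

$(i)$ \emph{Schr\"odinger and Helmholtz crystals.} Let the crystal be described by
\[
-\nabla\cdot a\nabla u+qu=\mu\varrho u,
\]
where $a$ is a constant real positive definite matrix. We show, by a variant of the argument of Thomas \cite{T}, that no Fermi surface contains a segment of any direction.

Suppose that one contains a segment $k_0+t\nu$, where $\nu\cdot a\nu=1$. By the analytic Fredholm theorem, the operator
\[
(-i\nabla+k_0+t\nu)\cdot a(-i\nabla+k_0+t\nu)+q-\mu\varrho
\]
on $\R^3/\Z^3$ is non-invertible for all complex $t$. Its first term is diagonal in the Fourier basis, with entries $(t-t_n)(t-\bar t_n)$, $n\in\Z^3$. Here $-\operatorname{Re}t_n$ is the component of $k_0+2\pi n$ along $\nu$ in the metric $a$, and $\im t_n\ge0$ is the length of the orthogonal component.

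For large $R$, only $O(R^2)$ points $t_n$ lie within distance $1$ of the rectangle $\{|\operatorname{Re}t|\le1,\ R\le\im t\le2R\}$. The discs of radius $cR^{-1/2}$ around them cannot cover the rectangle if $c$ is small. At an uncovered point all entries have modulus at least $cR^{1/2}$. For large $R$ the operator is then invertible, a contradiction.

Thus Theorems \ref{LAP} and \ref{AC} hold for every such crystal and every junction in it. The defects may also change the leading coefficients, and they may be discontinuous and anisotropic.

$(ii)$ \emph{Acoustics.} If $a(x)$ is a positive periodic scalar function of class $W^{2,\infty}$ times a constant matrix, the substitution of $u$ by its product with the square root of that function reduces the crystal to case $(i)$. So (F) holds again.

$(iii)$ \emph{Elasticity and other systems.} Here the theorems apply to crystals which satisfy (F). We do not claim that all crystals do.

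$(iv)$ \emph{Tight-binding models.} The proof of Theorem \ref{LAP} uses only (\ref{hyp}), the compactness and exponential decay of the matrix elements, and (F). It therefore applies directly to lattice Hamiltonians $H$ of this form.

\subsection{Remaining questions}

The set $\mathcal U$ contains all energies at which the Bloch eigenvalues have locally constant multiplicity. If the singular points of $\mathcal B$ are isolated, as for bands which touch only at Weyl points, then $\mathcal U$ misses only countably many energies. In that case Theorem \ref{AC} covers the whole continuous subspace. When a curve of conical crossings sweeps an interval of energies, we have proved limiting absorption in that interval but not completeness.

We do not exclude eigenvalues. In particular, a flat guided band may give an eigenvalue of infinite multiplicity, which then belongs to $\mathcal E$.

Finally, the dimension matters. In the plane every group velocity lies in the span of two arms, so the proof of Proposition \ref{two} does not apply. In dimensions above three the sets $S_\lambda$ need not be finite.

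\end{document}
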